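\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\df}{\mathsf{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hxi}{\widehat{\xi}}
\newcommand{\hzeta}{\widehat{\zeta}}
\DeclareMathOperator*{\osc}{osc}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Quasilinear parabolic Anderson systems]{Global solutions of quasilinear generalized parabolic Anderson systems in the plane}
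\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the renormalised system
\[
\partial_t u-a^{ij}(u)\partial_{ij}u=\sum_k g_k(u)\,\xi_k,
\]
with a vector-valued unknown and two-dimensional space white noises $\xi_k$, is almost surely well posed for all times, on the whole plane and on the torus. No smallness is assumed, and there is no comparison principle. The main tool is an estimate, linear in the oscillation of $u$, for the distance from $u$ to the solutions of the homogeneous equation. It is proved by induction on scales from the Krylov--Safonov inequality.
\end{abstract}

\maketitle

\section{Introduction}

Regularity structures \cite{Hai} and paracontrolled calculus \cite{GIP} give a meaning, for short times, to many parabolic equations driven by distributions. Quasilinear equations were first treated by Otto and Weber \cite{OW}, Furlan and Gubinelli \cite{FG}, and Bailleul, Debussche and Hofmanov\'a \cite{BDH}. The last two works solve
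\[
\partial_tu-a(u)\Delta u=g(u)\xi
\]
on the two-dimensional torus up to a small random time, for a space white noise $\xi$. The local theory has since been greatly extended \cite{GH,BHK,BGN}. We address here existence and uniqueness for all times and in infinite volume. We do so for the general form of the model mentioned in \cite{BDH},
\begin{equation}\label{EqMain}
\partial_t u-a^{ij}(u)\partial_{ij}u=\sum_{k=1}^m g_k(u)\,\xi_k,\qquad u(0)=u_0,
\end{equation}
where $u$ takes values in $\RR^n$ and $a(u)$ is a symmetric $2\times2$ matrix.

The global results known to us for such nonlinear equations concern a scalar unknown. For the semilinear model on the torus, Chandra, de Lima Feltes and Weber \cite{CFW} and Shen, Zhu and Zhu \cite{SZZ1} turn the dangerous term into a transport term, which the scalar maximum principle does not see. This method was recently carried over to the plane \cite{SZZ2}. Esquivel and Schwarzfischer \cite{ES} and Sauer and Steele \cite{SS} reach the full subcritical regime in finite volume by comparison with solutions started from constants. For scalar quasilinear equations in finite volume there are global results for special one-dimensional models \cite{FX,BGN}, and a priori bounds in divergence form \cite{TW}. For a system, the dangerous term couples the gradients of the components, and solutions are not ordered.

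Fix a smooth radial probability density $\varphi$ supported in $B_{1/4}$. For $0<\epsilon\leq1$ set $\varphi_\epsilon:=\epsilon^{-2}\varphi(\cdot/\epsilon)$, $\xi_k^\epsilon:=\varphi_\epsilon*\xi_k$ and
\[
c^\epsilon:=-\frac1{2\pi}\int\log|y|\,(\varphi_\epsilon*\varphi_\epsilon)(y)\,dy=\frac{|\log\epsilon|}{2\pi}+c^1 .
\]
Write $\lg x:=\log(e+|x|)$. Let $\mathcal I$ be the set of functions $u_0:\RR^2\to\RR^n$ such that $\|u_0\|_{C^\theta(B_1(x))}\lesssim\lg^\nu x$ for some $\theta,\nu>0$. A function on $[0,\infty)\times\RR^2$ is \emph{tempered} if it grows at most polynomially in space on each bounded time interval. The notion of solution to \eqref{EqMain} is given in Section \ref{SecSetting}.

\begin{thm}\label{ThmMain}
Let $a,g_1,\dots,g_m$ be of class $C^3_b$ on $\RR^n$, with $\lambda\,\mathrm{Id}\leq a\leq\lambda^{-1}\mathrm{Id}$ for some $\lambda>0$. Let $\xi_1,\dots,\xi_m$ be independent white noises on $\RR^2$, or on $(\RR/2\pi\mathbb Z)^2$. There are a deterministic constant $C$ and a random variable $K$ with moments of all orders such that, almost surely, the following holds for every $u_0\in\mathcal I$.

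The system
\begin{equation}\label{EqReg}
\partial_t u^\epsilon-a^{ij}(u^\epsilon)\partial_{ij}u^\epsilon=\sum_k g_k(u^\epsilon)\,\xi^\epsilon_k-c^\epsilon\sum_k\Big\{D\Big(\frac{g_k}{\sqrt{\det a}}\Big)g_k\Big\}(u^\epsilon)
\end{equation}
has a unique tempered classical solution on $[0,\infty)\times\RR^2$ with initial value $u_0$. As $\epsilon\downarrow0$, these solutions converge locally uniformly on $[0,\infty)\times\RR^2$, and locally in $\mcC^\alpha$ at positive times for every $\alpha<1$. The limit $u$ does not depend on $\varphi$, and it is the unique tempered solution of \eqref{EqMain}. One has $u(t)\in\mathcal I$ for all $t$, and
\begin{equation}\label{EqBound}
|u(t,x)|+\sup_\epsilon|u^\epsilon(t,x)|\leq Ce^{Ct}\Big(\sup_y e^{-|x-y|}|u_0(y)|+K\lg^{12}x\Big).
\end{equation}
\end{thm}

By uniqueness, the solutions form a semiflow on $\mathcal I$. They are periodic if the noise and $u_0$ are, and the logarithm in \eqref{EqBound} can then be dropped. For $n=m=1$ and a scalar diffusivity, the counterterm is $c^\epsilon(g'g/a-a'g^2/a^2)$, as in \cite{BDH}. To our knowledge the theorem is new already for semilinear systems on the torus, and for the scalar quasilinear equation on the plane. It does not contain the scalar semilinear results quoted above, which allow rougher noises.

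The following heuristic explains why one can expect it. Write $\LL$ for the operator $\partial_t-a^{ij}(u)\partial_{ij}$. Where $u$ changes by an amount of order one over a distance $\ell$, the frequencies of the noise above $1/\ell$ average out. The others exert a force of size $1/\ell\approx|\nabla u|$. The system should then behave like the inequality $|\LL u|\lesssim|\nabla u|$, which implies $\LL|u|^2\lesssim|u|^2$ for any number of components. There is no room to spare: the usual bound $\xi\in C^{-1-\kappa}$ produces $|\nabla u|^{1+\kappa}$, and the computation fails. We use instead that planar white noise has regularity exactly $-1$ when measured in $L^q$ with $q<\infty$, a fact proved on the torus by Veraar \cite{Ver}. This has to be done for an operator whose coefficients are, at large scales, no better than measurable.

Section \ref{SecSetting} sets up the equation and proves Theorem \ref{ThmMain} in four steps. The central one is Proposition \ref{PropLarge}. Some auxiliary lemmas are proved in the Appendix.

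\medskip
\noindent\textbf{Notations.}
\begin{itemize}
\item Points are written $z=(t,x)$, with $|z-z'|:=|x-x'|\vee|t-t'|^{1/2}$. Cylinders are cut at time zero: $Q_r(z):=((t-r^2)_+,t]\times B_r(x)$. After rescaling we use $Q_r:=(-r^2,0]\times B_r$. A number is \emph{dyadic} if it is an integer power of $2$. The oscillation of a function is the diameter of its range. Repeated indices $i,j\in\{1,2\}$ are summed.
\item $C^s$ and $\mcC^s$ are the spatial and parabolic H\"older--Besov spaces, possibly with values in a Hilbert space. On a ball or a cylinder they are spaces of restrictions, with norm $\|\cdot\|_s$. For $0<s<1$ we take $\|\cdot\|_s=\|\cdot\|_{L^\infty}+[\,\cdot\,]_s$, with the usual seminorm. The product is a continuous local operation from $\mcC^s\times\mcC^{s'}$ to $\mcC^{s'}$ if $s\geq s'$ and $s+s'>0$; see \cite{BCD}. By approximation, it obeys the usual rules of calculus.
\item We fix $\alpha\in(\frac34,1)$. Unless stated otherwise, implicit constants depend only on $a$, the $g_k$ and $\alpha$.
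\end{itemize}

\section{Controlled setting}\label{SecSetting}

We first rewrite \eqref{EqReg} as a first order system in which every product is classical. As in \cite{OW,FG,GH}, the reference function depends on a frozen value of the diffusion matrix. Renormalising a square of gradients, so that only classical products remain, is an idea used for the linear model in \cite{HL}.

Let $\mathcal A$ be the open set of symmetric matrices with $\frac\lambda2\mathrm{Id}<A<\frac2\lambda\mathrm{Id}$, and consider the Sobolev spaces $E:=H^8(\mathcal A)^m$ and $E':=H^8(\mathcal A^2)^{m\times m}$. For $y\in\RR^n$ define linear maps $G(y):E\to\RR^n$ and $H(y):E'\to\RR^n$ by
\begin{align*}
G(y)X&:=\sum_kg_k(y)X_k(a(y)),\\
H(y)\Theta&:=\sum_{k,l}\frac{d}{ds}\Big|_{s=0}g_l\big(y+sg_k(y)\big)\,\Theta_{kl}\big(a(y),a(y+sg_k(y))\big).
\end{align*}
By Sobolev embedding, $G$ is $C^3_b$ and $H$ is $C^2_b$. The formula $(P\star P')_{kl}(A,A'):=A^{ij}P_{i,k}(A)P'_{j,l}(A')$ defines a continuous bilinear map from $E^2\times E^2$ to $E'$, and
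\begin{equation}\label{EqStar}
H(y)(P\star P')=a^{ij}(y)\,\big(DG(y)[G(y)P_i]\big)P'_j .
\end{equation}

Suppose that $X,S:\RR^2\to E$ are smooth and that, for all $A,A'\in\mathcal A$,
\begin{equation}\label{EqLift}
\begin{split}
\xi^\epsilon_k&=S_k(A)-A^{ij}\partial_{ij}X_k(A),\\
\Theta_{kl}(A,A')&=(\nabla X\star\nabla X)_{kl}(A,A')-c^\epsilon\delta_{kl}(\det A')^{-1/2}.
\end{split}
\end{equation}
For a $C^{1,2}$ function $u$, set $p:=\nabla u-G(u)\nabla X$. Then \eqref{EqStar} gives
\[
a^{ij}(u)\partial_{ij}u=a^{ij}(u)\big\{\partial_ip_j+(DG(u)[p_i])\partial_jX+G(u)\partial_{ij}X\big\}+H(u)(\nabla X\star\nabla X),
\]
while $a^{ij}(u)G(u)\partial_{ij}X=G(u)S-\sum_kg_k(u)\xi^\epsilon_k$. So $u$ solves \eqref{EqReg} if and only if
\begin{equation}\label{EqSystem}
\begin{split}
\nabla u&=p+G(u)\nabla X,\qquad\partial_tu=a^{ij}(u)\partial_ip_j+\mathcal R,\\
\mathcal R&:=a^{ij}(u)(DG(u)[p_i])\partial_jX+G(u)S+H(u)\Theta .
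\end{split}
\end{equation}

\begin{defn}
An \textbf{enhanced noise} is a triple $\hxi=(X,S,\Theta)$ on $\RR^2$ which is locally in $C^\alpha(E)\times C^{-1/2}(E)\times C^{-1/2}(E')$. On a ball $B$ we set
\[
\|\hxi\|_B:=[X]_\alpha+\|S\|_{-1/2}+\|\Theta\|_{-1/2}.
\]
A \textbf{solution} is a continuous function $u$ on $[0,\infty)\times\RR^2$ for which \eqref{EqSystem} holds at positive times, with $(u,p)$ locally in $\mcC^\alpha\times\mcC^{1/2}$ there.
\end{defn}

All the products in \eqref{EqSystem} are well defined since $\alpha>\frac12$. The enhanced noise attached to white noise is built in Section \ref{SecRenorm}.

The system has two symmetries. The first is \emph{rescaling} around $z$ by $r\leq1$. One composes all functions with $(s,y)\mapsto(t+r^2s,x+ry)$, and multiplies $p$ by $r$ and $S,\Theta$ by $r^2$. The seminorm of $X$ then gains a factor $r^\alpha$, and the norms of $S$ and $\Theta$ gain a factor $Cr^{3/2}$. The second is \emph{tilting} by $b\in E^2$, which leaves $u$ and $S$ unchanged:
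\begin{equation}\label{EqTilt}
X\to X-b_ix_i,\qquad p\to p+G(u)b,\qquad\Theta\to\Theta-b\star\nabla X-\nabla X\star b+b\star b .
\end{equation}
Indeed, by \eqref{EqStar}, the term $a^{ij}(u)\partial_ip_j$ increases by $a^{ij}(u)(DG(u)[p_i])b_j+H(u)(\nabla X\star b)$, and $\mathcal R$ decreases by the same amount. It is thus natural to measure $X$ modulo affine functions, by
\[
\omega_r(x):=r^\alpha\inf_{b\in E^2}\big[y\mapsto X(y)-b_iy_i\big]_{\alpha,B_r(x)} .
\]

\begin{defn}
Let $\Gamma,K\geq1$ and $N(x):=K\lg^3x$. An enhanced noise is \textbf{of class} $(\Gamma,K)$ if, for all $x\in\RR^2$ and all dyadic $r\leq1/N(x)$,
\[
\|\hxi\|_{B_2(x)}\leq N(x),\qquad\|\omega_r\|_{L^{12}(B_1(x))}\leq\Gamma r .
\]
\end{defn}

We shall compare solutions with solutions of a linear equation. Let $\LL=\partial_t-\mathsf a^{ij}(t,x)\partial_{ij}$, where $\lambda\,\mathrm{Id}\leq\mathsf a\leq\lambda^{-1}\mathrm{Id}$ and $\mathsf a$ is continuous, and locally H\"older at positive times. \emph{Whenever a solution $u$ is given, we take $\mathsf a=a(u)$.} Classical solutions of $\LL h=0$ are called \emph{caloric}. Under $\PP_z$, let $Z_s=(t-s,Y_s)$, for $0\leq s\leq t$, be the strong Markov diffusion with generator $-\LL$ started from $z$; see \cite{SV}. Let $\tau_Q$ be its exit time from a cylinder $Q$. For continuous $f$, the function $z\mapsto\EE_zf(Z_{\tau_Q})$ is caloric in $Q$. We define the \textbf{defect} of $f$ in $Q$ by
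\[
\df(f;Q):=\sup_{z\in Q}\big|f(z)-\EE_zf(Z_{\tau_Q})\big| .
\]
By optional stopping, $\df(f;Q)\leq2\|f-h\|_{L^\infty(Q)}$ for every caloric $h$ that is continuous on $\overline Q$, and
\begin{equation}\label{EqStop}
\big|f(z)-\EE_zf(Z_\sigma)\big|\leq2\,\df(f;Q)\qquad\text{for $z\in Q$ and stopping times }\sigma\leq\tau_Q .
\end{equation}
In the following three classical facts, the constants do not depend on the regularity of $\mathsf a$.
\begin{itemize}
\item \emph{Gaussian tails} \cite{SV}. For $q>0$, we have $\PP_z(\sup_{s\leq r^2\wedge t}|Y_s-x|\geq qr)\leq4e^{-cq^2}$.
\item \emph{Krylov's estimate} \cite{Kry}. For $z\in Q=Q_r(t',x')$ and a Borel function $\phi\geq0$,
\[
\EE_z\int_0^{\tau_Q}\phi(Y_s)\,ds\lesssim r^{4/3}\|\phi\|_{L^3(B_r(x'))}.
\]
\item \emph{The Krylov--Safonov estimates} \cite{KS}. Let $J\geq2$. If $\psi\geq0$ is caloric in $(t-2J^2r^2,t]\times B_{2Jr}(x)$, then $\psi\leq C_J\psi(z)$ on $[t-J^2r^2,t-r^2]\times B_{Jr}(x)$. There is also $\theta_0\in(0,1)$ such that $\osc_{Q_{\kappa r}(z)}h\lesssim\kappa^{\theta_0}\osc_{Q_r(z)}h$ for $\kappa\leq1$, whenever $t>r^2$ and $h$ is caloric in $Q_r(z)$.
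\end{itemize}

\subsection{Small oscillations}

This step contains all the analysis of singular products. It is a perturbation argument in the spirit of Caffarelli \cite{Caf}. The important point is that the bound \eqref{EqSmall1} involves the noise alone.

\begin{prop}\label{PropSmall}
There is $\delta_0>0$ with the following property. Let $(u,p)$ and $(\tilde u,\tilde p)$ belong to $\mcC^\alpha\times\mcC^{1/2}$ on $Q_2$, and solve \eqref{EqSystem} there with enhanced noises $\hxi$ and $\hzeta$. If $\osc_{Q_2}u+\|\hxi\|_{B_2}\leq\delta_0$, then
\begin{equation}\label{EqSmall1}
\df(u;Q_1)\lesssim\|\hxi\|_{B_2}.
\end{equation}
If $\varepsilon:=\osc_{Q_2}u+\osc_{Q_2}\tilde u+\|\hxi\|_{B_2}+\|\hzeta\|_{B_2}\leq\delta_0$, then, with $\Delta:=\|\hxi-\hzeta\|_{B_2}$,
\begin{align}
\|u-\tilde u\|_{\alpha,Q_1}+\|p-\tilde p\|_{1/2,Q_1}&\lesssim\|u-\tilde u\|_{L^\infty(Q_2)}+\Delta,\label{EqSmall2}\\
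\df(u-\tilde u;Q_1)&\lesssim\varepsilon\|u-\tilde u\|_{L^\infty(Q_2)}+\Delta.\label{EqSmall3}
\end{align}
\end{prop}

\begin{proof}
Set $\mcN(Q):=[u]_{\alpha,Q}+\|p\|_{1/2,Q}$. Assume first that $\eta:=\|\hxi\|_{B_1}\lesssim1$ and $\mcN(Q_1)\leq\delta_1$, with $\delta_1$ so small that Lemma \ref{LemSchauder} applies to $\mathsf a=a(u)$. We may subtract a constant from $X$ so that $X(0)=0$. With the paraproduct of Lemma \ref{LemPara}, set
\[
W:=\Pi_{G(u)}X,\qquad W^\sharp:=\nabla W-G(u)\nabla X,\qquad v:=u-W .
\]
Then $\nabla v=p-W^\sharp$, and \eqref{EqSystem} gives
\[
\LL v=F:=\mathcal R-\partial_tW+a^{ij}(u)\partial_iW^\sharp_j .
\]
Lemma \ref{LemPara} and the product estimate yield $\|W\|_\alpha+\|W^\sharp\|_{1/2}+\|F\|_{-1/2}\lesssim\eta$ on $Q_1$. Lemma \ref{LemSchauder} thus provides a caloric function $h$ with $\|u-h\|_\alpha+\|p-\nabla h\|_{1/2}\lesssim\eta$ on $Q_1$. Together with the interior estimate for $h$, this gives
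\begin{equation}\label{EqOneStep}
\df(u;Q_1)\lesssim\eta,\qquad\mcN(Q_{1/2})\lesssim\osc_{Q_1}u+\eta .
\end{equation}

We now remove the assumption on $\mcN(Q_1)$. Let $\mcN_r(z)$ be the value of $\mcN(Q_1)$ after rescaling around $z$ by $r$. For dyadic $r\leq1$, let $\mcN^*_r$ be the supremum of $\mcN_r(z)$ over the points $z$ with $Q_{2r}(z)\subset Q_2$. It tends to $0$ with $r$. Chaining along segments gives $\mcN_{2r}(z)\lesssim\sup_{z'\in Q_{2r}(z)}\mcN_{r/2}(z')$, and $Q_{2r}(z')\subset Q_{4r}(z)$ for these points $z'$. So, for $r\leq\frac12$, \eqref{EqOneStep} shows that
\[
\mcN^*_r\leq\delta_1\quad\Longrightarrow\quad\mcN^*_{2r}\leq C\big(\osc_{Q_2}u+\|\hxi\|_{B_2}\big).
\]
If $C\delta_0\leq\delta_1$, induction from small scales gives this bound on $\mcN^*_r$ for every dyadic $r\leq1$. Hence \eqref{EqOneStep} applies, and \eqref{EqSmall1} follows.

For two solutions, set $\mcD(Q):=\|u-\tilde u\|_{\alpha,Q}+\|p-\tilde p\|_{1/2,Q}$. We know that both solutions have $\mcN^*_r\lesssim\varepsilon$. For $\Phi\in C^2_b$ we have $\|\Phi(u)-\Phi(\tilde u)\|_\alpha\lesssim\|\Phi\|_{C^2_b}\|u-\tilde u\|_\alpha$ on $Q_1$. Each term of $W$, $W^\sharp$ and $F$ is linear in the enhanced noise, and multilinear in such functions $\Phi(u)$ and in $p$. Therefore
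\[
\|W-\tilde W\|_\alpha+\|W^\sharp-\tilde W^\sharp\|_{1/2}+\|F-\tilde F\|_{-1/2}\lesssim\varepsilon\mcD(Q_1)+\Delta .
\]
Since $\|\nabla\tilde v\|_{1/2}\lesssim\varepsilon$, the same bound holds in $\mcC^{-1/2}$ for
\[
\LL(v-\tilde v)=F-\tilde F+\big(a^{ij}(u)-a^{ij}(\tilde u)\big)\partial_{ij}\tilde v .
\]
Lemma \ref{LemSchauder} gives, as above,
\[
\df(u-\tilde u;Q_1)\lesssim\varepsilon\mcD(Q_1)+\Delta,\qquad\mcD(Q_{1/2})\lesssim\|u-\tilde u\|_{L^\infty(Q_1)}+\varepsilon\mcD(Q_1)+\Delta .
\]
Define $\mcD^*_r$ like $\mcN^*_r$. The second inequality, rescaled, gives $\mcD^*_{2r}\lesssim\|u-\tilde u\|_{L^\infty(Q_2)}+\varepsilon\mcD^*_r+\Delta$ for $r\leq\frac12$. Since $\sup_{r\leq1}\mcD^*_r$ is finite, the middle term can be absorbed if $\delta_0$ is small. This proves \eqref{EqSmall2}, and then \eqref{EqSmall3}.
\end{proof}

\subsection{Large oscillations}

The next statement does not refer to any singular equation. It turns a bound on the defect in cylinders of small oscillation into a linear bound in all cylinders.

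\begin{prop}\label{PropLarge}
Given $\delta,\Gamma>0$, there is a dyadic $R_0\leq\frac18$, depending only on $\lambda,\delta,\Gamma$, with the following property. Let $B$ be a ball and $f$ a continuous function from $[0,T]\times\overline B$ to a Euclidean space. For each dyadic $\ell$, let $\eta_\ell\geq0$ be a Borel function with $\|\eta_\ell\|_{L^{12}(B)}\leq\Gamma\ell$. Assume that, whenever $4\ell^2<t\leq T$ and $B_{2\ell}(x)\subset B$,
\begin{equation}\label{EqHyp}
\osc_{Q_{2\ell}(z)}f\leq\delta\quad\Longrightarrow\quad\df(f;Q_\ell(z))\leq\inf_{B_\ell(x)}\eta_\ell .
\end{equation}
Then, for all dyadic $R\leq R_0$ and all $z$ with $0<t\leq T$ and $B_{2R}(x)\subset B$,
\begin{equation}\label{EqConcl}
\df(f;Q_R(z))\leq R^{4/5}\Big(1+\osc_{Q_{2R}(z)}f\Big).
\end{equation}
\end{prop}

\begin{proof}
Constants in this proof depend only on $\lambda$ and $\delta$. Fix a dyadic $R\leq\frac18$ and a point $\bar z$ as in the statement. Set $Q:=Q_R(\bar z)$, $Q^*:=Q_{2R}(\bar z)$ and $M:=1+\osc_{Q^*}f$. We shall prove that
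\begin{equation}\label{EqGoal}
\df(f;Q)\leq C\,\Gamma R^{5/6}M
\end{equation}
under either of the following assumptions:
\begin{itemize}
\item[(I)] $\osc_{Q^*}f\leq\delta$;
\item[(II)] \eqref{EqConcl} holds for all centres and all dyadic radii smaller than $R$.
\end{itemize}
This is enough. Choose $R_0$ with $C\Gamma R_0^{1/30}\leq1$. By uniform continuity, (I) gives \eqref{EqConcl} for all sufficiently small radii, and (II) carries it up to $R_0$.

Start the diffusion from a point $z_0\in Q$, write $\EE$ for $\EE_{z_0}$, and set $\tau:=\tau_Q\leq R^2$. For dyadic $r\leq R$ and $z\in Q$, introduce an oscillation with tails,
\[
O_r(z):=\sup\Big\{|f(z')-f(z)|\Big(1\vee\frac{|z-z'|}r\Big)^{-2}\,;\ z'\in Q^*,\ t'\leq t\Big\}.
\]
It is nondecreasing in $r$ and at most $M$. For $q\geq1$, and for $z'\in Q$ with $t'\leq t$, it satisfies
\begin{equation}\label{EqO}
\osc_{Q_{qr}(z)\cap Q^*}f\leq2q^2O_r(z),\qquad O_r(z')\leq5\Big(1\vee\frac{|z-z'|}r\Big)^2O_r(z).
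\end{equation}
We use two discrete energies,
\[
e(r)^2:=\EE\sum_{j\geq0}\one_{jr^2<\tau}\,O_r(Z_{jr^2})^2,\qquad V(r)^2:=\EE\sum_{j\geq0}\big|f(Z_{(j+1)r^2\wedge\tau})-f(Z_{jr^2\wedge\tau})\big|^2 .
\]
Write $\varrho:=r/R$. Each sum has at most $\varrho^{-2}$ nonzero terms, so $e(r),V(r)\leq M/\varrho$. The first two steps show that, under (II),
\begin{equation}\label{EqEnergy}
e(r)\lesssim M+\varrho^{-1/4}.
\end{equation}
For $\varrho\leq\frac14$, let $q$ be the dyadic number with $q\leq\varrho^{-1/20}<2q$. Then $qr\leq R/2$, and $Q_{2qr}(z)\subset Q^*$ for $z\in Q$. Since $r\leq\varrho$, assumption (II) gives
\begin{equation}\label{EqInd}
\df(f;Q_{qr}(z))\leq(qr)^{4/5}\big(1+8q^2O_r(z)\big)\lesssim\varrho^{3/4}+\varrho^{1/20}O_r(z).
\end{equation}
When the right hand side is squared, summed along the times $jr^2<\tau$ and averaged, the result is bounded by a multiple of $\mathfrak e(r)^2$, where
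\[
\mathfrak e(r):=\varrho^{-1/4}+\varrho^{1/20}e(r).
\]

\smallskip
\emph{Step 1: the increments are almost orthogonal.} This is the computation behind L\^e's stochastic sewing lemma \cite{Le}. Let $z\in Q$ and let $\sigma$ be the exit time from $Q_{qr}(z)$. Apply \eqref{EqStop} at time $r^2\wedge\tau\wedge\sigma$. On the event $\{\sigma<r^2\wedge\tau\}$ the path moves by at least $qr$, so the Gaussian tails give
\[
\big|\EE_zf(Z_{r^2\wedge\tau})-f(z)\big|\leq2\,\df(f;Q_{qr}(z))+Cq^{-1}O_r(z)\lesssim\varrho^{3/4}+\varrho^{1/20}O_r(z).
\]
Write the $j$-th increment in $V(r)$ as $\mu_j+d_j$, where $d_j$ is its conditional expectation at time $jr^2$. We have just shown that $\EE\sum_j|d_j|^2\lesssim\mathfrak e(r)^2$. The $\mu_j$ are orthogonal, so $\EE\sum_j|\mu_j|^2$ is unchanged if they are added in consecutive groups of four. Such a group differs from an increment in $V(2r)$ by a sum of four terms $d_j$. The triangle inequality gives
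\begin{equation}\label{EqV}
V(r)\leq V(2r)+C\,\mathfrak e(r).
\end{equation}

\smallskip
\emph{Step 2: the increments control the oscillations.} Let $J\geq2$ be a dyadic constant, to be chosen, and take $\varrho$ so small that $q\geq2J$. For $z\in Q$, set
\[
U:=[t-J^2r^2,t-r^2]\times B_{Jr}(x),\qquad o(z):=\sup_{U\cap Q^*}|f-f(z)|,
\]
with $o(z)=0$ if this set is empty. Consider $z_1=(t-r^2,x_1)\in Q$. If $|x_1-x|<Jr/2$, we distinguish the points $z'$ with $|z'-z_1|\leq Jr/2$ from the others, and get $O_r(z_1)\leq2o(z)+4J^{-2}O_{Jr}(z_1)$. In any case $O_r(z_1)\leq O_{Jr}(z_1)$. By \eqref{EqO} and the Gaussian tails,
\begin{equation}\label{EqLag}
\EE_z\big[\one_{r^2<\tau}\,O_r(Z_{r^2})^2\big]\leq8\,o(z)^2+CJ^{-4}O_{Jr}(z)^2 .
\end{equation}
Comparing each time $jr^2$ with the preceding multiple of $J^2r^2$ gives likewise
\begin{equation}\label{EqGrid}
\EE\sum_j\one_{jr^2<\tau}\,O_{Jr}(Z_{jr^2})^2\leq CJ^2e(Jr)^2 .
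\end{equation}
In these two inequalities $C$ does not depend on $J$.

We claim that, with $s_0:=2J^2r^2$,
\begin{equation}\label{EqHarnack}
o(z)^2\leq C_J\Big\{\EE_z\big|f(Z_{s_0\wedge\tau})-f(z)\big|^2+M^2\,\PP_z(\tau\leq s_0)+\varrho^{3/2}+\varrho^{1/10}O_r(z)^2\Big\}.
\end{equation}
If $t\leq s_0$, then $\tau\leq s_0$ and there is nothing to prove. Otherwise, let $\sigma$ be the exit time from $U':=(t-s_0,t]\times B_{qr}(x)\subset Q_{qr}(z)$. The function
\[
\psi(z'):=\EE_{z'}\big|f(Z_\sigma)-f(z)\big|^2
\]
is nonnegative and caloric in $U'$. For $z'\in U$, \eqref{EqStop}, Jensen's inequality and the Harnack inequality give
\[
|f(z')-f(z)|\leq2\,\df(f;Q_{qr}(z))+\psi(z')^{1/2}\leq2\,\df(f;Q_{qr}(z))+\big(C_J\psi(z)\big)^{1/2}.
\]
We bound the defect by \eqref{EqInd}. In $\psi(z)$, the event $\{\sigma=s_0\}$ accounts for the first two terms of \eqref{EqHarnack}. The event $\{\sigma<s_0\}$ contributes at most $4e^{-cq^2/(2J^2)}q^4O_r(z)^2\leq C_Jq^{-2}O_r(z)^2$. This proves the claim.

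Now apply \eqref{EqLag} and \eqref{EqHarnack} at $z=Z_{jr^2}$ on $\{jr^2<\tau\}$, sum over $j$ and take expectations. An increment over a time $s_0$ is a sum of $2J^2$ increments over times $r^2$. Moreover, at most $2J^2$ indices satisfy $jr^2<\tau\leq jr^2+s_0$. The term $j=0$ in $e(r)^2$ is at most $M^2$. With \eqref{EqGrid}, we obtain
\[
e(r)^2\leq CJ^{-2}e(Jr)^2+C_J\big(M^2+V(r)^2+\mathfrak e(r)^2\big).
\]
Fix $J$ so that $CJ^{-2}\leq\frac1{16}$. Let $\varrho_1$ be a small dyadic constant and $e^*(r):=\max_{r\leq r'\leq R}e(r')$. For $\varrho<\varrho_1$, summing \eqref{EqV} gives
\[
V(r)\leq M/\varrho_1+C\varrho^{-1/4}+C\varrho_1^{1/20}e^*(r).
\]
For $\varrho\geq\varrho_1$ we have $e(r)\leq M/\varrho_1$. Altogether, for every dyadic $r\leq R$,
\[
e^*(r)\leq\big(\tfrac14+C\varrho_1^{1/20}\big)e^*(r)+C\big(M/\varrho_1+\varrho^{-1/4}\big),
\]
with $C$ independent of $\varrho_1$. Choosing $\varrho_1$ small proves \eqref{EqEnergy}.

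\smallskip
\emph{Step 3: a walk with variable step.} Let $\ell_*$ be the largest dyadic number not exceeding $R/(8M)$. For $z\in Q$, let $\ell(z)$ be the largest dyadic $\ell\leq\ell_*\wedge\frac{\sqrt t}4$ such that $\osc_{Q_{2\ell}(z)}f\leq\delta$. By \eqref{EqHyp} and uniform continuity, Lemma \ref{LemWalk} applies with
\[
D(z):=\inf_{B_{\ell(z)}(x)}\eta_{\ell(z)}\leq\Gamma\ell(z)^{5/6}\leq\Gamma R^{5/6}.
\]
In the notation of that lemma, set $\ell_s:=\ell(\overline Z_s)$ and $\pi_\ell:=R^{-2}\,\EE\int_0^\tau\one_{\ell_s=\ell}\,ds\leq1$. We have $D(\overline Z_s)\leq\eta_{\ell_s}(Y_s)$. H\"older's inequality and Krylov's estimate give
\[
\EE\int_0^\tau\one_{\ell_s=\ell}\,\eta_\ell(Y_s)\,ds\lesssim(R^2\pi_\ell)^{3/4}\big(R^{4/3}\|\eta_\ell\|_{L^{12}}^4\big)^{1/4}\leq\Gamma R^{11/6}\,\ell\,\pi_\ell^{3/4}.
\]
Consequently
\begin{equation}\label{EqSum}
\big|f(z_0)-\EE f(Z_\tau)\big|\lesssim\Gamma R^{5/6}\Big(1+\sum_{\ell\leq\ell_*}\frac R\ell\,\pi_\ell^{3/4}\Big).
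\end{equation}

Let $\ell<\ell_*$, and suppose that $s<\tau$ and $\ell_s=\ell$. By maximality, either $t_0-s<64\ell^2$, or $\osc_{Q_{4\ell}(\overline Z_s)}f>\delta$. The first case contributes at most $64(\ell/R)^2$ to $\pi_\ell$. The second is excluded under (I). To treat it under (II), write $s\in[j\ell^2,(j+1)\ell^2)$ and set $s':=(j-1)_+\ell^2$. The current step of the walk began after time $s'$, so
\[
Q_{4\ell}(\overline Z_s)\subset Q^*\cap Q_{q'\ell}(Z_{s'}),\qquad q':=6+|Y_s-Y_{s'}|/\ell .
\]
By \eqref{EqO}, we have $\delta\leq2q'^2O_\ell(Z_{s'})$. The conditional moments of $q'$ at time $s'$ are bounded, so the second case has probability at most $C\,\EE[\one_{s'<\tau}O_\ell(Z_{s'})^2]$. Integrating in $s$ and using \eqref{EqEnergy}, we find under either assumption that
\[
\pi_\ell\lesssim(\ell/R)^2M^2+(\ell/R)^{3/2}.
\]
The sum in \eqref{EqSum} is therefore at most a constant times
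\[
\frac R{\ell_*}+\sum_{\ell<\ell_*}\Big\{\Big(\frac\ell R\Big)^{1/2}M^{3/2}+\Big(\frac\ell R\Big)^{1/8}\Big\}\lesssim M .
\]
As $z_0\in Q$ was arbitrary, this proves \eqref{EqGoal}.
\end{proof}

We apply this to $u$ with an affine function appended to it. The extra components make the oscillation large at all the scales where the noise is not yet small.

\begin{cor}\label{CorLinear}
There is a dyadic $R_0\leq\frac18$, depending on $\Gamma$ but not on $K$, such that every solution driven by an enhanced noise of class $(\Gamma,K)$ satisfies
\[
\df(u;Q_R(z))\leq R^{4/5}\Big(CN(x)^4+\osc_{Q_{2R}(z)}u\Big)
\]
for all $z$ with $t>0$ and all dyadic $R\leq R_0$.
\end{cor}

\begin{proof}
Fix $x_0$ and set $B:=B_1(x_0)$, $N:=N(x_0)$ and $\ell_1:=cN^{-4}$, with $c\leq1$ small. Let $f(t,x):=(u(t,x),x/\ell_1)$. Affine functions are caloric, so $f$ and $u$ have the same defects. We check \eqref{EqHyp} with $\delta:=\min(1,\delta_0/2)$.

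If $\osc_{Q_{2\ell}(z)}f\leq\delta$, then $4\ell\leq\ell_1$. Rescale around $z$ by $\ell$. On $B_2$, the rescaled noise satisfies $[X]_\alpha\lesssim N\ell^\alpha$ and $\|S\|_{-1/2}+\|\Theta\|_{-1/2}\lesssim N\ell^{3/2}$. Choose a tilt $b$ after which $[X]_\alpha\leq\omega_{2\ell}(x)+\ell$. It has size $|b|\lesssim N\ell^\alpha$. By \eqref{EqTilt}, the tilted noise has norm at most a constant times
\[
\omega_{2\ell}(x)+\ell+N\ell^{3/2}+N^2\ell^{2\alpha}\lesssim\omega_{2\ell}(x)+\ell .
\]
Since $\omega_{2\ell}(x)\lesssim N\ell^\alpha\leq\sqrt\ell$, this norm is at most $\delta_0/2$ if $c$ is small. Moreover $\omega_{2\ell}(x)\leq\omega_{4\ell}(y)$ for $y\in B_\ell(x)$. So \eqref{EqSmall1} gives \eqref{EqHyp} with $\eta_\ell:=C(\omega_{4\ell}+\ell)\one_{4\ell\leq\ell_1}$. As $\ell_1\leq1/N$, we have $\|\eta_\ell\|_{L^{12}(B)}\lesssim\Gamma\ell$. It remains to apply Proposition \ref{PropLarge} at the points $(t,x_0)$.
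\end{proof}

\subsection{Global bounds and stability}

We can now prove the deterministic form of Theorem \ref{ThmMain}.

\begin{thm}\label{ThmAbstract}
Let $u$ and $\tilde u$ be tempered solutions, driven by enhanced noises $\hxi$ and $\hzeta$ of class $(\Gamma,K)$.

\emph{(a)} With a constant $C$ that depends on $\Gamma$ but not on $K$,
\[
|u(t,x)|\leq Ce^{Ct}\Big(\sup_ye^{-|x-y|}|u_0(y)|+N(x)^4\Big).
\]

\emph{(b)} Assume that both initial values have $C^\theta(B_1(x))$ norm at most $K\lg^\nu x$ for all $x$, where $0<\theta\leq\frac45$ and $\nu\geq12$. Given $T>0$, there are constants $\beta>0$ and $C$, depending on $T,\Gamma,K,\theta,\nu$, such that
\begin{equation}\label{EqHolder}
|u(z)|+r^{-\beta}\osc_{Q_r(z)}u\leq C\lg^\nu x\qquad(0<t\leq T,\ r\leq1),
\end{equation}
and, for every $\mathsf R\geq3$,
\begin{equation}\label{EqStab}
\sup_{[0,T]\times B_{\mathsf R}}|u-\tilde u|\leq e^{C(\log\mathsf R)^{2\nu/\beta}}\Big(\|u_0-\tilde u_0\|_{L^\infty(B_{3\mathsf R})}+\sup_{|x|\leq3\mathsf R}\|\hxi-\hzeta\|_{B_1(x)}+e^{-\mathsf R}\Big).
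\end{equation}
In particular, there is at most one tempered solution with a given initial value in $\mathcal I$.
\end{thm}

\begin{proof}
(a) Fix a dyadic $r\leq R_0$ with $2r^{4/5}\leq\frac18$. By Corollary \ref{CorLinear}, Lemma \ref{LemMax} applies to $f=u$ with $b(x)=\sup_{B_1(x)}|u_0|+CN(x)^4$. Let the radius in that lemma tend to infinity. The boundary term vanishes because $u$ is tempered, and $e^{-|x-x_0|}N(x)^4\lesssim N(x_0)^4$.

(b) The bound \eqref{EqHolder} follows from (a), Corollary \ref{CorLinear} and Lemma \ref{LemHolder}, with an exponent $\beta<\alpha$. It also holds for $\tilde u$.

Set $w:=u-\tilde u$ and $P:=(\log\mathsf R)^\nu$, and let $\Delta$ be the supremum of the noise differences in \eqref{EqStab}. Let $r\leq\frac18$ be the largest dyadic number with $Pr^\beta\leq c$, for a small constant $c$. Fix $z\in(0,T]\times B_{2\mathsf R}$. For $z'\in Q_r(z)$, set $\ell=\ell(z'):=\frac14(r\wedge\sqrt{t'})$. After rescaling around $z'$ by $\ell$, the parameter $\varepsilon$ of Proposition \ref{PropSmall} is at most $CP\ell^\beta\leq\delta_0$. So \eqref{EqSmall3} gives
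\[
\df(w;Q_{\ell(z')}(z'))\leq C\ell(z')^\beta\Big(P\sup_{Q_{2r}(z)}|w|+\Delta\Big).
\]
Apply Lemma \ref{LemWalk} in $Q_r(z)$. For a walk started at time $t_0$ we have $\ell(\overline Z_s)\geq\frac14(r\wedge\sqrt{t_0-s})$, and hence $\int_0^\tau\ell(\overline Z_s)^{\beta-2}ds\leq Cr^\beta$. If $c$ is small, we obtain
\[
\df(w;Q_r(z))\leq Cr^\beta\Big(P\sup_{Q_{2r}(z)}|w|+\Delta\Big)\leq\frac18\sup_{Q_{2r}(z)}|w|+\Delta .
\]
Now use Lemma \ref{LemMax}, with radius $\mathsf R$, around each point of $B_{\mathsf R}$. Since $r^{-2}\leq CP^{2/\beta}$, and $|w|\leq CP$ on $[0,T]\times B_{3\mathsf R}$, this gives \eqref{EqStab}. Uniqueness follows by letting $\mathsf R\to\infty$, after enlarging $K$ if necessary.
\end{proof}

\subsection{Renormalisation}\label{SecRenorm}

Let $\chi$ be a smooth radial function, equal to $1$ on $B_{1/2}$ and supported in $B_{3/4}$. For $A\in\mathcal A$ set
\[
\mathsf K_A(x):=-\frac{\chi(x)}{4\pi\sqrt{\det A}}\log\big(x\cdot A^{-1}x\big).
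\]
Then $-A^{ij}\partial_{ij}\mathsf K_A$ is the Dirac mass at $0$ minus a smooth compactly supported function $\mathsf k_A$. The Fourier transform of $\mathsf K_A$, and those of its derivatives in $A$, are $O((1+|\zeta|)^{-2})$. Set
\[
X^\epsilon_k(A):=\mathsf K_A*\xi^\epsilon_k,\qquad S^\epsilon_k(A):=\mathsf k_A*\xi_k^\epsilon,
\]
and define $\Theta^\epsilon$ by \eqref{EqLift}. The first identity of \eqref{EqLift} holds by construction. We write $\hxi^\epsilon$ for this enhanced noise.

\begin{lem}\label{LemNoise}
Almost surely, $\hxi^\epsilon$ converges on every ball to an enhanced noise $\hxi^0$ that does not depend on $\varphi$. There are a deterministic $\Gamma$ and a random $K$ with moments of all orders such that all the $\hxi^\epsilon$, for $0\leq\epsilon\leq1$, are of class $(\Gamma,K)$.
\end{lem}

\begin{proof}
We estimate random variables that depend only on the noise in a ball of radius $3$. They have the same law for the torus and for the plane, so we work on the plane.

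By stationarity, $\EE(\nabla X^\epsilon\star\nabla X^\epsilon)_{kl}(A,A')=\EE[(\xi^\epsilon_k-S^\epsilon_k(A))X^\epsilon_l(A')]$. Since $\varphi$ is radial, the definition of $c^\epsilon$ gives
\[
\EE\,\Theta^\epsilon_{kl}(A,A')=-\delta_{kl}\Big\{\frac1{8\pi^2\sqrt{\det A'}}\int_{\mathbb S^1}\log\big(v\cdot A'^{-1}v\big)\,dv+\int\mathsf K_{A'}\,\big(\mathsf k_A*\varphi_\epsilon*\varphi_\epsilon\big)\Big\}.
\]
This converges in $E'$ to a limit independent of $\varphi$. The centred part $\mathring\Theta^\epsilon$ is a double Wiener integral. Let $\Delta_j$ be the Littlewood--Paley blocks and fix $0<\kappa<1-\alpha$. From $|\widehat\varphi(\epsilon\zeta)-\widehat\varphi(\epsilon'\zeta)|\lesssim|\epsilon-\epsilon'|^\kappa|\zeta|^\kappa$ we get
\begin{align*}
\EE\big|\Delta_j(X^\epsilon-X^{\epsilon'})(x)\big|_E^2&\lesssim|\epsilon-\epsilon'|^{2\kappa}\,2^{-2j(1-\kappa)},\\
\EE\big|\Delta_j(\mathring\Theta^\epsilon-\mathring\Theta^{\epsilon'})(x)\big|_{E'}^2&\lesssim|\epsilon-\epsilon'|^{2\kappa}\int_{|\zeta+\zeta'|\lesssim2^j}\frac{(|\zeta|+|\zeta'|)^{2\kappa}\,d\zeta\,d\zeta'}{(1+|\zeta|)^2(1+|\zeta'|)^2}\lesssim|\epsilon-\epsilon'|^{2\kappa}\,2^{3j\kappa}.
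\end{align*}
The same bounds hold for the fields themselves, without the factor $|\epsilon-\epsilon'|^{2\kappa}$, and $S^\epsilon$ is a Gaussian field with a smooth kernel. Hypercontractivity, Besov embedding and Kolmogorov's criterion in $\epsilon$ give the almost sure convergence. They also bound the $L^q(\Omega)$ norm of $\sup_\epsilon\|\hxi^\epsilon\|_{B_1(x)}$ by $Cq$ for large $q$. This variable thus has an exponential tail, uniformly in $x$. The limits are the Wiener integrals of the unmollified kernels.

Next consider $\omega_r$ for $X=X^0$ and $r\leq1$. Take $b:=\nabla(\varphi_r*X)(x)$ and $y,y'\in B_1$. The Fourier multiplier of the increment below is $O(r^2|\zeta|^2|y-y'|)$ for $r|\zeta|\leq1$, and $O(1\wedge r|\zeta||y-y'|)$ otherwise. Hence
\[
\EE\big|X(x+ry)-X(x+ry')-rb\cdot(y-y')\big|_E^2\lesssim r^2|y-y'|^2\log\frac4{|y-y'|}.
\]
Kolmogorov's criterion gives $\EE\,\omega_r(x)^{12}\lesssim r^{12}$. So $\Psi:=\|\omega_r\|_{L^{12}(B_1(x))}$ has mean at most $Cr$.

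The variable $\Psi$ is a seminorm of $\xi$. If $\xi$ is replaced by a function $\phi\in L^2$, then $\|D^2X\|_{L^2}\lesssim\|\phi\|_{L^2}$, and the Sobolev--Poincar\'e inequality gives $\omega_r(y)\lesssim r\|D^2X\|_{L^2(B_r(y))}$. As a function of $y$, the last norm is $O(\|\phi\|_{L^2})$ in $L^\infty$ and $O(r\|\phi\|_{L^2})$ in $L^2$. It is therefore $O(r^{1/6}\|\phi\|_{L^2})$ in $L^{12}$, and $\Psi$ is $Cr^{7/6}$-Lipschitz along the Cameron--Martin space. Gaussian concentration \cite{Bog} states that an $L$-Lipschitz functional exceeds its mean by $s$ with probability at most $e^{-s^2/(2L^2)}$. It yields
\[
\PP\big(\Psi>(C+1)r\big)\leq\exp(-cr^{-1/3}).
\]

Sum this bound over $x\in\mathbb Z^2$ and over dyadic $r\leq1/(K\lg^3x)$. For large $K$ the sum is at most $Ce^{-cK^{1/3}}$. The same holds for the sum over $x\in\mathbb Z^2$ of the probabilities that $\sup_\epsilon\|\hxi^\epsilon\|_{B_1(x)}>K\lg^3x$. By convexity, the function $\omega_r$ of $X^\epsilon$ is at most the convolution of $\varphi_\epsilon$ with that of $X^0$. Finally, any ball of radius $3$ is covered by a bounded number of unit balls centred on $\mathbb Z^2$. Multiplying $\Gamma$ and $K$ by constants completes the proof.
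\end{proof}

A solution of \eqref{EqMain} is, by definition, a solution driven by $\hxi^0$.

\begin{proof}[Proof of Theorem \ref{ThmMain}]
We work on the event of Lemma \ref{LemNoise}, which does not depend on $u_0$. For fixed $\epsilon$, the right hand side of \eqref{EqReg} is bounded by $C_\epsilon N(x)$. So Lemma \ref{LemClassical} provides a tempered classical solution $u^\epsilon$. Any such solution is a solution driven by $\hxi^\epsilon$. Theorem \ref{ThmAbstract} thus gives its uniqueness, and the bound \eqref{EqBound} with $K^4$ in place of $K$.

In \eqref{EqStab}, let first $\epsilon,\epsilon'\to0$ and then $\mathsf R\to\infty$. This shows that $u^\epsilon$ converges locally uniformly to a tempered function $u$. By \eqref{EqHolder}, Proposition \ref{PropSmall} applies in small cylinders around any point with $t>0$, uniformly in $\epsilon$. So \eqref{EqSmall2} shows that $(u^\epsilon,p^\epsilon)$ converges locally in $\mcC^\alpha\times\mcC^{1/2}$ at positive times. By continuity of the products, the limit solves \eqref{EqSystem} with noise $\hxi^0$. It is the only tempered solution, and is therefore independent of $\varphi$. The bound \eqref{EqHolder} gives $u(t)\in\mathcal I$. Finally, the argument applies along a sequence of exponents $\alpha$ increasing to $1$.
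\end{proof}

\appendix
\section{Auxiliary results}

The first two lemmas are variants of standard facts of paradifferential calculus and Schauder theory.

\begin{lem}\label{LemPara}
There is a bilinear map $(f,X)\mapsto\Pi_fX$ on $\mcC^\alpha(Q_1)\times C^\alpha(B_1)$ such that
\[
\|\Pi_fX\|_\alpha+\|\nabla\Pi_fX-f\nabla X\|_{1/2}+\|\partial_t\Pi_fX\|_{-1/2}\lesssim\|f\|_\alpha\|X\|_\alpha .
\]
\end{lem}

\begin{proof}
Extend $f$ and $X$ by bounded linear operators, and regard $X$ as a time-independent function. Let $\Pi_fg$ and $\Pi(f,g)$ be Bony's paraproduct and resonant term for the parabolic Littlewood--Paley decomposition. The paraproduct maps $L^\infty\times\mcC^s$ to $\mcC^s$, and $\mcC^{s'}\times\mcC^s$ to $\mcC^{s+s'}$ if $s'<0$. The resonant term maps $\mcC^{s'}\times\mcC^s$ to $\mcC^{s+s'}$ if $s+s'>0$; see \cite{BCD}. We have
\[
\nabla\Pi_fX-f\nabla X=\Pi_{\nabla f}X-\Pi_{\nabla X}f-\Pi(f,\nabla X),\qquad\partial_t\Pi_fX=\Pi_{\partial_tf}X .
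\]
These belong to $\mcC^{2\alpha-1}$ and $\mcC^{2\alpha-2}$ respectively, and $2\alpha>\frac32$.
\end{proof}

\begin{lem}\label{LemSchauder}
Assume that $[\mathsf a]_{\alpha,Q_1}$ is small enough. Let $v\in\mcC^\alpha(Q_1)$ be such that $\nabla v\in\mcC^{1/2}(Q_1)$ and $\LL v\in\mcC^{-1/2}(Q_1)$. Then there is a caloric function $h$ in $Q_1$ with
\[
\|v-h\|_{3/2,Q_1}\lesssim\|\LL v\|_{-1/2,Q_1},\qquad[h]_{\alpha,Q_{1/2}}+\|\nabla h\|_{1/2,Q_{1/2}}\lesssim\osc_{Q_1}h .
\]
\end{lem}

\begin{proof}
Let $A:=\mathsf a(0)$, and extend $\mathsf a-A$ to the whole space with a small $\mcC^\alpha$ norm. Let $\mcC^s_+$ be the space of restrictions to $\{t<0\}$ of the elements of $\mcC^s$ that vanish for $t<-2$. By the Schauder estimates for the heat kernel, $\LL_A:=\partial_t-A^{ij}\partial_{ij}$ is an isomorphism from $\mcC^{s+2}_+$ to $\mcC^s_+$ for $s=\pm\frac12$, uniformly in $A$. By the product estimate and a Neumann series, so is $\LL$.

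Extend $\LL v$ to an element $F$ of $\mcC^{-1/2}_+$ of comparable norm, and set $h:=v-\LL^{-1}F$. Let $\chi'$ be a smooth cutoff that vanishes near the parabolic boundary of $Q_1$. Then $\LL(\chi'h)\in\mcC^{1/2}_+$, and so $\LL_A(\chi'h)\in\mcC_+^{-1/2}$. Uniqueness for the heat equation gives $\chi'h\in\mcC^{3/2}_+$, and the two isomorphisms then give $\chi'h\in\mcC_+^{5/2}$. Thus $h$ is a classical solution. The last bound is the interior Schauder estimate \cite{Lie}.
\end{proof}

The next three lemmas describe what bounds on defects imply. The function $f$ is assumed continuous on the closure of the cylinders involved.

\begin{lem}\label{LemWalk}
Let $Q$ be a cylinder and $\tau:=\tau_Q$. Let $\ell$ and $D$ be Borel functions on $Q$ such that $c(1\wedge\sqrt t)\leq\ell(z)\leq\sqrt t$ for some $c>0$, and $\df(f;Q_{\ell(z)}(z))\leq D(z)$. Set $\sigma_0:=0$. As long as $\sigma_i<\tau$, let $\sigma_{i+1}$ be the first exit time from $Q_{\ell(Z_{\sigma_i})}(Z_{\sigma_i})$ after $\sigma_i$, and set $\overline Z_s:=Z_{\sigma_i}$ for $\sigma_i\leq s<\sigma_{i+1}$. Then, for $z_0\in Q$,
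\[
\big|f(z_0)-\EE_{z_0}f(Z_\tau)\big|\lesssim\sup_QD+\EE_{z_0}\int_0^\tau\frac{D(\overline Z_s)}{\ell(\overline Z_s)^2}\,ds,
\]
with a constant that depends only on $\lambda$.
\end{lem}

\begin{proof}
Set $\sigma_{i+1}:=\sigma_i$ once $\sigma_i\geq\tau$. By continuity of paths, the $\sigma_i$ cannot accumulate before time $t_0$, so $\sigma_i\wedge\tau\to\tau$. Let $D_i$ and $\ell_i$ be the values of $D$ and $\ell$ at $Z_{\sigma_i}$. By \eqref{EqStop}, the left hand side is at most $2\,\EE\sum_i\one_{\sigma_i<\tau}D_i$. By the Gaussian tails, the conditional mean of $\sigma_{i+1}-\sigma_i$ on $\{\sigma_i<\tau\}$ is at least a constant times $\ell_i^2$. The left hand side is therefore at most
\[
C\,\EE\sum_i\one_{\sigma_i<\tau}\,D_i\,\ell_i^{-2}(\sigma_{i+1}-\sigma_i).
\]
The steps completed by time $\tau$ give the integral. There is at most one other step, and it lasts at most $\ell_i^2$.
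\end{proof}

\begin{lem}\label{LemMax}
Let $r\leq\frac18$ and $\mathsf R\geq1$. Assume that, for all $z\in(0,T]\times B_{\mathsf R}(x_0)$,
\[
\sup_{B_1(x)}|f(0,\cdot)|\leq b(x),\qquad\df(f;Q_r(z))\leq\frac18\sup_{Q_{2r}(z)}|f|+b(x).
\]
Then, for $t\leq T$, and with $C$ depending only on $\lambda$,
\[
|f(t,x_0)|\leq e^{Ct/r^2}\Big(8\sup_{x\in B_{\mathsf R}(x_0)}e^{-|x-x_0|}b(x)+e^{-\mathsf R}\sup_{[0,T]\times B_{\mathsf R+1}(x_0)}|f|\Big).
\]
\end{lem}

\begin{proof}
Set $w(t,x):=e^{Ct/r^2+|x-x_0|}$. Let $\mathsf m$ be the maximum of $|f|/w$ on $[0,T]\times\overline B_{\mathsf R+1}(x_0)$, attained at $z$. If $t=0$ or $|x-x_0|\geq\mathsf R$, the result is clear. Otherwise let $\tau$ be the exit time from $Q_r(z)$. By the Gaussian tails, $\PP_z(\tau<t,\,\tau\leq cr^2)\leq\frac14$ for some $c>0$. Choose $C$ with $e^{-cC}\leq\frac18$. Distinguishing the events $\{\tau=t\}$ and $\{\tau<t\}$, we get
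\[
\mathsf m\,w(z)\leq\EE_z|f(Z_\tau)|+\df(f;Q_r(z))\leq2b(x)+\mathsf m\,w(z)\,e^{2r}\big(\tfrac14+\tfrac18+\tfrac18\big).
\]
Since $e^{2r}\leq\frac32$, this gives $\mathsf m\leq8b(x)/w(z)$.
\end{proof}

\begin{lem}\label{LemHolder}
Let $0<\theta\leq1$ and let $R_0\leq1$ be dyadic. Assume that $\osc_{Q_{R_0}(z)}f\leq P$ and that
\[
\df(f;Q_r(z))+\osc_{B_r(x)}f(0,\cdot)\leq Pr^\theta
\]
for all dyadic $r\leq R_0$. Then $\osc_{Q_r(z)}f\leq CPr^\beta$ for $r\leq R_0$, where $\beta:=\frac12\min(\theta,\theta_0/2)$ and $C$ depends only on $\lambda,\theta,R_0$.
\end{lem}

\begin{proof}
Write $o(r):=\osc_{Q_r(z)}f$ and $h(z'):=\EE_{z'}f(Z_{\tau_{Q_r(z)}})$, so that $\osc h\leq o(r)$. Let $\kappa\leq\frac14$ be dyadic. If $t>\kappa r^2$, the Krylov--Safonov estimate in $Q_{\sqrt\kappa r}(z)$ gives $\osc_{Q_{\kappa r}(z)}h\lesssim\kappa^{\theta_0/2}o(r)$. If $t\leq\kappa r^2$, a path started in $Q_{\kappa r}(z)$ reaches time zero before leaving $B_r(x)$ with probability at least $1-C\kappa$. Then $|h-f(0,x)|\leq\osc_{B_r(x)}f(0,\cdot)+C\kappa\,o(r)$ on $Q_{\kappa r}(z)$. In both cases
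\[
o(\kappa r)\leq C\kappa^{\theta_0/2}o(r)+2Pr^\theta .
\]
Choose $\kappa$ with $C\kappa^{\theta_0/2}\leq\frac12\kappa^\beta$ and iterate.
\end{proof}

\begin{lem}\label{LemClassical}
Let $u_0\in\mathcal I$, and let $F:\RR^2\times\RR^n\to\RR^n$ be locally Lipschitz with $|F(x,y)|\lesssim1+|x|$. Then $\partial_tu-a^{ij}(u)\partial_{ij}u=F(x,u)$ has a tempered classical solution on $[0,\infty)\times\RR^2$ with initial value $u_0$.
\end{lem}

\begin{proof}
Given a locally H\"older function $v$, take $\mathsf a=a(v)$ and set
\[
\Phi v(z):=\EE_z\Big[u_0(Y_t)+\int_0^tF\big(Y_s,v(Z_s)\big)\,ds\Big].
\]
This is the unique tempered classical solution of $\LL u=F(x,v)$ with initial value $u_0$. Uniformly in $v$, we have $|\Phi v(z)|\lesssim(1+t)^2(1+|x|)$, and $\df(\Phi v;Q_r(z))\lesssim r^2(1+|x|)$ for $r\leq1$. By Lemma \ref{LemHolder}, $\Phi$ takes values in a fixed set $\mathcal K$ defined by this growth bound and by local H\"older bounds. This set is convex, and compact for locally uniform convergence. Interior Schauder estimates and uniqueness for the linear equation show that $\Phi$ is continuous on $\mathcal K$. The Schauder--Tychonoff theorem gives a fixed point.
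\end{proof}

\end{document}
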